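\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{exam}{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\title{The Plateau width of mean convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We develop a min-max theory for the functional that assigns to a curve in the boundary of a Riemannian three-manifold the least area of a surface spanning it, as proposed by Ambrozio, Montezuma and Santos. When the boundary is strictly mean convex, we prove that the min-max value is attained by a smooth embedded curve. This curve bounds either an area-minimising free boundary surface of index at most one, or two area-minimising surfaces whose contact angles obey Snell's law with a constant ratio. If there are no stable free boundary minimal surfaces, the min-max value is the least critical value of the functional.
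\end{abstract}

\maketitle

\section{Introduction}

\subsection{The width of embedded circles}
The width of a convex plane curve is a mountain pass value of the distance between two of its points. Ambrozio, Montezuma and Santos \cite{AMS} turned this observation into a definition for circles in Riemannian manifolds. For the boundary of a totally convex disc without stable free boundary geodesics, they showed that the width is the least non-trivial critical value of the distance. It is realised by a free boundary minimising geodesic of index one, or by two minimising geodesics with the same extremities that balance each other. The theory was extended to pairs of points on spheres in \cite{MR}, and related to the ambient geometry in \cite{AMM}.

The distance between two points is the value of a one-dimensional Plateau problem. In Section 1.11 of \cite{AMS}, the authors proposed the next step: a min-max theory for the area of the solutions of the Plateau problem, regarded as a function of a Jordan curve on a sphere in a three-manifold. This is a non-local and non-smooth functional on an infinite-dimensional space, and it does not control the length of the curve. As far as we know, no existence theorem for its min-max critical points has been available. We prove one here, with full regularity.

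\subsection{The width of a surface}
Throughout the paper, $(\Omega,g)$ is a compact connected Riemannian three-manifold whose boundary $\Sigma$ is connected and strictly mean convex. If $E\subset\Omega$ has finite perimeter, we write $P(E)$ for its perimeter in the interior of $\Omega$, and $E_\Sigma\subset\Sigma$ for its trace. The \textit{Plateau functional} of a measurable set $A\subset\Sigma$ is
\[
\A(A)=\min_E\,\big(P(E)+|E_\Sigma\,\Delta\,A|\big).
\]
Suppose $A$ is a \textit{smooth region}, by which we mean that $\Gamma=\partial A$ is a non-empty smooth embedded closed curve, possibly disconnected. Then every minimiser $E$ is bounded by $A$ and by a smooth properly embedded minimal surface $S$ with $\partial S=\Gamma$ and $|S|=\A(A)$. We call these surfaces \textit{area-minimising}. If $\Omega$ is a ball, $\A(A)$ is simply the least area of a surface in $\Omega$, of any topological type, with boundary $\Gamma$.

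\begin{defi}
A sweepout of $\Sigma$ is a family of measurable sets $\{A_t\}_{t\in[0,1]}$, continuous for the area of the symmetric difference, with $A_0=\emptyset$ and $A_1=\Sigma$. The Plateau width of $\Sigma$ is
\[
\mathcal S(\Sigma)=\inf_{\{A_t\}}\ \max_{t\in[0,1]}\A(A_t).
\]
\end{defi}

\subsection{Regular and critical curves}
Let $\X$ be the space of smooth vector fields on $\Omega$ that are tangent to $\Sigma$. Denote by $\delta S(X)$ and $\delta^2S(X)$ the first two derivatives of the area of $S$ along the flow of $X\in\X$. If $S$ is minimal, with outward conormal $\nu$, then
\[
\delta S(X)=\int_{\partial S}\langle X,\nu^T\rangle,
\]
where $\nu^T$ is the component of $\nu$ tangent to $\Sigma$. The surface is \textit{free boundary} if $\nu^T\equiv0$, and then its \textit{index} is that of $\delta^2S$.

In analogy with \cite{AMS}, a smooth region is \textit{regular} if some $X\in\X$ satisfies $\delta S(X)<0$ for all of its area-minimising surfaces, and it is \textit{critical} otherwise.

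\subsection{The min-max theorem}

\begin{thmA}
The width satisfies $0<\mathcal S(\Sigma)<|\Sigma|/2$. There exists a smooth critical region $A$ with $\A(A)=\mathcal S(\Sigma)$, whose boundary $\Gamma$ has one of the following properties.
\begin{itemize}
\item[$i)$] $\Gamma$ bounds an area-minimising surface that is free boundary and has index at most one.
\item[$ii)$] $\Gamma$ bounds two area-minimising surfaces $S_1$, $S_2$, neither of them free boundary, and there are constants $a_1,a_2>0$ such that
\begin{equation}\label{snell}
a_1\nu_1^T+a_2\nu_2^T=0\quad\text{along }\Gamma .
\end{equation}
Moreover, $a_1\delta^2S_1(X)+a_2\delta^2S_2(X)\geq0$ for every $X\in\X$ with $\delta S_1(X)=0$.
\end{itemize}
\end{thmA}

Equation \eqref{snell} is Snell's law. Put $S_1$ in one half of the double of $\Omega$ and $S_2$ in the other. They form a closed minimal surface, refracted along $\Sigma$, for the area weighted by $a_1$ and $a_2$ in the two halves. Both alternatives occur. In Example \ref{exam2} the boundary is a strictly convex round sphere and alternative $i)$ fails.

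\subsection{The least critical value}
Consider the assumption
\begin{itemize}
\item[$(\star)$] \textit{$\Omega$ contains no connected, two-sided, properly embedded, stable free boundary minimal surface with non-empty boundary.}
\end{itemize}
It holds if $\Omega$ has non-negative Ricci curvature and strictly convex boundary. The following is the three-dimensional counterpart of Theorem B of \cite{AMS}.

\begin{thmB}
If $(\star)$ holds, then $\mathcal S(\Sigma)$ is the minimum of $\A$ among smooth critical regions, and in alternative $i)$ of Theorem A the index is exactly one.
\end{thmB}

\subsection{Sweepouts by Jordan curves}
The width can be computed with very simple sweepouts.

\begin{thmC}
Let $f$ be any Morse function on $\Sigma$. Then
\[
\mathcal S(\Sigma)=\inf_{\psi\in\operatorname{Diff}(\Sigma)}\ \max_{t}\ \A\big(\psi(\{f\leq t\})\big).
\]
In particular, if $\Sigma$ is a sphere, it suffices to consider smooth foliations of the complement of two points by Jordan curves.
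\end{thmC}

Thus Theorem A realises the min-max value of the least area over sweepouts of a mean convex sphere by Jordan curves.

\subsection{Methods and earlier work}
In the Almgren--Pitts theory with free boundary \cite{Pit,LZ,GLWZ}, the surfaces of a sweepout vary continuously. Here they may jump between different solutions of one Plateau problem, and alternative $ii)$ records such a jump. Another difficulty is that minimising sequences of curves may oscillate wildly. Also, minimisers need not attain rough boundary values, even in convex domains (\textit{cf.} \cite{ST}).

We relax $\A$ to a continuous function on a compact convex set, and look for a point of mountain pass type in the spirit of Hofer \cite{Hof}. This leads to a dichotomy. In one case, a version of Pitts' argument with two disjoint annuli gives a varifold to which the theorem of Li and Zhou applies. In the other, we obtain a pair of generalised surfaces that locally minimises the larger of its two areas. Most of the paper concerns the regularity of such pairs.

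Snell's law for perimeters with discontinuous weights is known when regularity is assumed, see for instance \cite{CMV}. We need to prove the regularity, including at points where a sheet is tangent to $\Sigma$. For unequal weights we use an improvement of flatness by barriers, in the manner of \cite{Sav,DFS}. For equal weights, tangency leads to a quasilinear version of the unstable free boundary problem of Monneau and Weiss \cite{MW}. The idea of excluding its singular points by instability is theirs. We give a direct argument that respects the constraint that the two areas be equal. Theorem C uses a rearrangement argument of Bienstock and Seymour \cite{BS}.

\subsection{Perspectives}
Theorem A does not control the number of components of $\Gamma$ or the genus of the surfaces, and we do not treat the Plateau problem restricted to discs. It is natural to ask for such versions, for higher dimensions, and for min-max with more parameters.

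\subsection{Plan for the paper}
Section \ref{secbasic} introduces the relaxed functional, and Section \ref{secminmax} proves the dichotomy. Section \ref{secpairs} attaches weights to a locally minimising pair. Sections \ref{secunequal} and \ref{secequal} treat unequal and equal weights. The main theorems are proved in Section \ref{secproofs}, and Section \ref{secexamples} contains the examples.

\section{Basic properties of the Plateau functional}\label{secbasic}

We regard $\Omega$ as a domain in a larger manifold, and refer to \cite{Mag} for sets of finite perimeter. Near a point of $\Sigma$ we use Fermi coordinates that are normal on $\Sigma$. In them, $\Omega$ is the half-space $\{z\geq0\}$, $\Sigma$ is the plane $\Pi=\{z=0\}$, and the metric is Euclidean at the origin.

Let $\K$ be the set of measurable functions $u:\Sigma\to[0,1]$, with the weak$^*$ topology. It is compact, convex and metrisable, and the characteristic functions of smooth regions are dense in it. A \textit{state} is a pair $s=(E,u)$, where $E$ has finite perimeter and $u\in\K$. States converge if the sets converge in $L^1$ and the functions converge in $\K$. Define
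\[
\ell(s)=P(E)+\int_\Sigma|\one_{E_\Sigma}-u|,\qquad \A(u)=\min_E\ell(E,u).
\]
The number $\ell(s)$ is the mass of the varifold $V_s$ formed by the interior reduced boundary of $E$, with density one, and by $\Sigma$, with density $|\one_{E_\Sigma}-u|$. Flows of vector fields in $\X$ act on states, and push their varifolds forward. We identify a set $E$ with the state $(E,\one_{E_\Sigma})$. A state is \textit{minimising} if $\ell(E,u)=\A(u)$.

\begin{lemm}\label{lembasic}\hfill
\begin{itemize}
\item[$a)$] $\ell$ is lower semicontinuous with compact sublevel sets. If $s_k\to s$ and $\ell(s_k)\to\ell(s)$, then $V_{s_k}\to V_s$.
\item[$b)$] $\ell(E,\cdot)$ is affine and continuous. The function $\A$ is continuous on $\K$, and $1$-Lipschitz for the $L^1$ distance.
\item[$c)$] $\ell(E\cup F,\max(u,v))+\ell(E\cap F,\min(u,v))\leq\ell(E,u)+\ell(F,v)$. In particular, the minimisers for a given $u$ are closed under unions and intersections.
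\item[$d)$] Every state $s$ is a limit of sets $F_k$ with $P(F_k)\to\ell(s)$.
\end{itemize}
\end{lemm}
\begin{proof}
Let $N$ be the inward normal of $\Sigma$, and compute $D\one_E$ in the larger manifold. The vector measure $D\one_E-uN\,\mathcal H^2\llcorner\Sigma$ has total variation $\ell(s)$, and depends weakly continuously on $s$ when $\ell$ is bounded. So $a)$ follows from compactness in $BV$ and Reshetnyak's continuity theorem.

The first assertion of $b)$ holds because $|\one_{E_\Sigma}-u|=\one_{E_\Sigma}+(1-2\cdot\one_{E_\Sigma})u$. Hence $\A$ is upper semicontinuous and $1$-Lipschitz, and by $a)$ it is lower semicontinuous. Item $c)$ follows from the corresponding inequalities for $P$ and for the integrand.

For $d)$, by $b)$ we may assume $u=\one_A$ with $A$ smooth. Replace $E$ in the collar $\{z<\delta\}$ by $A\times[0,\delta)$. The slices of $E$ at height $\delta$ converge to $E_\Sigma$, so the perimeters of the new sets converge to $\ell(s)$ as $\delta\to0$.
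\end{proof}

Let $\Gamma(u)$ be the closed set of points of $\Sigma$ having no neighbourhood where $u=0$ almost everywhere, or $u=1$ almost everywhere.

\begin{lemm}\label{lembarrier}
Let $s=(E,u)$ be minimising and $S=\spt\|V_s\|$. Then $S\setminus\Sigma$ is a smooth embedded minimal surface, $\|V_s\|(B_r)\leq Cr^2$ for all small balls, and $S\cap\Sigma=\Gamma(u)$.
\end{lemm}
\begin{proof}
The first assertion is interior regularity, and the second follows by comparison with $E\setminus B_r$. Clearly $\Gamma(u)\subset S$. Suppose that $u=0$ near $x\in\Sigma$. There, $V_s$ is the whole boundary of $E$ in the larger manifold. So its first variation is non-negative for vector fields supported near $x$ that do not point out of $\Omega$. By White's maximum principle \cite{Whi}, the support of such a varifold contains no point at which the boundary is strictly mean convex. If $u=1$ near $x$, take complements.
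\end{proof}

For a smooth region $A$, this lemma, boundary regularity \cite{All2,HS} and Hopf's lemma show that the minimisers have trace $A$, and are bounded by smooth surfaces transversal to $\Sigma$.

A varifold is called \textit{stationary} if its first variation vanishes on $\X$. We will use the following results of Gr\"uter and Jost \cite{GJ}, see also \cite{LZ}.

\begin{thm}\label{thmGJ}
Let $V$ be stationary, or more generally have bounded mean curvature with respect to $\X$. At each $x\in\Sigma$, the ratio $\|V\|(B_r(x))/\pi r^2$ is non-decreasing up to a factor $e^{Cr}$. Its limit $\Theta(V,x)$ is upper semicontinuous on $\Sigma$, and the position vector is almost everywhere tangent to each tangent varifold at $x$.

If $V$ is integral, then $\Theta(V,x)\geq1/2$ for $x\in\Sigma\cap\spt\|V\|$. If equality holds, $V$ is near $x$ a $C^{1,\alpha}$ surface with multiplicity one that meets $\Sigma$ orthogonally. It is smooth if $V$ is stationary.
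\end{thm}

For a unit vector $e\in\Pi$ and $\theta\in[0,\pi]$, put
\[
n(e,\theta)=\sin\theta\,e+\cos\theta\,e_z,\qquad t(e,\theta)=-\cos\theta\,e+\sin\theta\,e_z .
\]
The \textit{page} of angle $\theta$ is the half-plane with edge $\Pi\cap\{e\cdot p=0\}$ that contains $t(e,\theta)$. For $0<\theta<\pi$ it bounds the \textit{wedge} $\{z>0,\ n(e,\theta)\cdot p<0\}$, whose trace is $\{e\cdot p<0\}$.

\begin{lemm}\label{lemcones}
A cone in the Euclidean half-space that locally minimises perimeter among sets with the same trace is empty, the whole half-space, or a wedge.
\end{lemm}
\begin{proof}
By interior regularity, the link of its interior boundary is a disjoint union of half great circles in the open hemisphere. Two of these are disjoint only if they have the same extremities. So the boundary consists of pages with a common edge. Two consecutive pages would enclose an angle less than $\pi$. Cutting that corner along a long piece of the edge would decrease the perimeter without changing the trace.
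\end{proof}

\section{The basic min-max alternative}\label{secminmax}

Write $W=\mathcal S(\Sigma)$. By the trace and Poincar\'e inequalities, for every $E$ there is $m\in\{0,1\}$ with $\int_\Sigma|\one_{E_\Sigma}-m|\leq CP(E)$, where $C\geq1$. Every sweepout contains a set of area $|\Sigma|/2$. Hence
\begin{equation}\label{eqpositive}
W\geq|\Sigma|/2C>0 .
\end{equation}

The open set $\{\A<W\}\subset\K$ is the union of the open convex sets $H_E=\{\ell(E,\cdot)<W\}$. Call its points \textit{red} if they lie in the component of the constant $0$, and \textit{blue} otherwise. Both colours are open conditions. A state $(E,u)$ with $\ell<W$ receives the colour of $u$. Since $H_E$ is convex, this is also the colour of the set $E$.

\begin{lemm}\label{lemcolour}\hfill
\begin{itemize}
\item[$a)$] The constant $1$ is blue, but $0$ and $1$ lie in the same component of $\{\A\leq W\}$.
\item[$b)$] For every $\eta>0$ there is $\delta>0$ such that two sets with $P(E),P(F)\leq W-\eta$ and $|E\Delta F|\leq\delta$ have the same colour.
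\end{itemize}
\end{lemm}
\begin{proof}
If $1$ were red, a finite chain of sets $H_E$, each meeting the next, would join $0$ to $1$. The intersections are open, so they contain characteristic functions. Inside $H_E$, any set $A$ is joined to $E_\Sigma$ by an $L^1$-continuous path of sets along which $|A\Delta E_\Sigma|$ decreases. We would obtain a sweepout with $\max\A<W$, which is impossible. On the other hand, the components of $0$ in the compact sets $\{\A\leq W+1/k\}$ contain $1$, and their intersection is connected.

If $b)$ fails, there are sets $E_k$, $F_k$ of different colours, with perimeter at most $W-\eta$, that converge to states $(G,u)$, $(G,v)$. Then $u,v\in H_G$ have the same colour. This contradicts the openness of the colours.
\end{proof}

A state with $\ell=W$ is \textit{red-accessible} if it is a limit of red states, and \textit{blue-accessible} if it is a limit of blue states.

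We recall the regularity theorem of Li and Zhou, in its mod $2$ form \cite[Theorem 4.6]{GLWZ}. A varifold $V$ is \textit{almost minimising} in an open set $U$ if, for every $\eps>0$, there are $\delta>0$ and a relative mod $2$ cycle $\tau$ within varifold distance $\eps$ of $V$ with the following property. No finite sequence $\tau=\tau_0,\dots,\tau_m$ with $\spt(\tau_j-\tau)\subset U$, consecutive flat distances at most $\delta$, and masses at most $\mathbf M(\tau)+\delta$, has $\mathbf M(\tau_m)<\mathbf M(\tau)-\eps$.

The theorem concerns a stationary varifold that is almost minimising in all sufficiently small annuli around each point. It says that such a varifold is a smooth embedded free boundary minimal surface with integer multiplicities, whose interior may touch $\Sigma$. In our setting, strict mean convexity excludes the touching.

If $U$ is a small annulus, $\tau=\partial F$ and $\delta$ is small, the isoperimetric lemma of \cite{LZ} gives $\tau_j=\partial F^j$, where $F^j=F$ outside $U$ and $|F^{j+1}\Delta F^j|\leq C\delta$.

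\begin{prop}\label{propbranch}
Let $s=(E,u)$ be a minimising state with $\ell(s)=W$. Suppose that $s$ is accessible from both colours, or from neither. Then $u$ is the characteristic function of a smooth region, and $V=V_s$ is a free boundary minimal surface of multiplicity one and index at most one.
\end{prop}
\begin{proof}
If $s$ is accessible from neither colour, it is a local minimum of $\ell$. Then $u=\one_{E_\Sigma}$, and $E$ minimises $P$ in small balls. So $V$ is stationary, stable, and almost minimising in small annuli.

Suppose now that $s$ is accessible from both colours. By Lemma \ref{lembasic}, there are a sequence of red sets and a sequence of blue sets converging to $s$, whose varifolds converge to $V$. Let $F_k$ denote either sequence.

If $\delta V(X)<0$ for some $X\in\X$, with flow $\phi_t$, there is $t_0>0$ such that $P(\phi_tF_k)$ decreases on $[0,t_0]$ for all large $k$, and $\ell(\phi_{t_0}s)<W$. Then $F_k$ has the colour of $\phi_{t_0}s$ for large $k$. This cannot hold for both sequences. So $V$ is stationary.

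\medskip\noindent\textbf{Claim}: \textit{$V$ is almost minimising in at least one of any two small annuli $U_1$, $U_2$ with disjoint closures.}\medskip

Suppose not. Then there is $\eps>0$ such that, for large $k$, the red set $F_k$ starts a chain of modifications in $U_1$ that ends with perimeter less than $W-\eps$. The steps, and the increase of perimeter along the chain, may be taken as small as we wish, depending on $k$. By Lemma \ref{lemcolour}, we may assume that the whole chain is red.

Pass to a subsequence. The last sets converge to a red state $s_1=(G_1,u_1)$ with $\ell(s_1)\leq W-\eps$, equal to $s$ outside $\overline U_1$. The chains converge, in the Hausdorff distance of $L^1(\Omega)$, to a connected set $\mathcal C_1$ containing $E$ and $G_1$. Each $G\in\mathcal C_1$ belongs to a state with $\ell\leq W$ that equals $s$ outside $\overline U_1$. In the same way, the blue sequence and $U_2$ give a blue state $s_2=(G_2,u_2)$ and a connected set $\mathcal C_2$.

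For $G\in\mathcal C_2$, let $G^*$ be equal to $G_1$ in $U_1$ and to $G$ elsewhere. The two modifications of $s$ have disjoint supports, so
\[
P(G^*)\leq\ell(s_1)+W-\ell(s)\leq W-\eps .
\]
By Lemma \ref{lemcolour}, the colour of $G^*$ is constant on $\mathcal C_2$. Since $E^*=G_1$, the set obtained from $E$ by making both modifications is red. By symmetry it is blue. This proves the Claim.

If $V$ fails to be almost minimising in one small annulus around a point, the Claim shows that it is almost minimising in all much smaller ones. Thus the regularity theorem applies in both cases. It gives $\|V\|(\Sigma)=0$, that is, $u=\one_{E_\Sigma}$. Hence $V$ is the smooth interior boundary of $E$, with multiplicity one. Its boundary is non-empty, because $\A(u)>0$.

It remains to bound the index in the second case. If it is at least two, there is a family of diffeomorphisms $\phi_t$ of $\Omega$, with $t$ in a small disc $D\subset\mathbb R^2$ and $\phi_0=\mathrm{id}$, such that $\ell(\phi_ts)$ has negative definite Hessian on $D$ and its maximum at $0$. The states $\phi_ts$, $t\in\partial D$, have $\ell<W$, and so they all have the same colour. For large $k$, the function $P(\phi_tF_k)$ is concave on $D$. It is therefore non-increasing along some radius. So $F_k$ has that same colour for both sequences, a contradiction.
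\end{proof}

\begin{defi}
A locally minimising pair is a triple $(E_1,E_2,u)$ such that $E_1\subset E_2$, the states $s_i=(E_i,u)$ are minimising with $\ell(s_i)=W$, and
\begin{equation}\label{eqlocmin}
\max\{\ell(F_1,v),\ell(F_2,v)\}\geq W
\end{equation}
for all $(F_1,F_2,v)$ in a neighbourhood of $(E_1,E_2,u)$.
\end{defi}

\begin{thm}\label{thmalt}
Either alternative $i)$ of Theorem A holds for some smooth region with $\A=W$, or there exists a locally minimising pair.
\end{thm}
\begin{proof}
Let $Z$ be the component of $\{\A\leq W\}$ that contains $0$ and $1$. If some $u\in Z$ is not in the closure of $\{\A<W\}$, then a minimising state for $u$ is accessible from neither colour, and Proposition \ref{propbranch} applies.

Otherwise, since $Z$ is connected, some $u\in Z$ is a limit of red points and a limit of blue points. Then $\A(u)=W$. Limits of minimising states give a red-accessible minimising state $(E,u)$ and a blue-accessible one $(E',u)$. By Proposition \ref{propbranch}, we may assume that every minimising state for $u$ is accessible from exactly one colour. The minimiser $E_1=E\cap E'$ then has the opposite colour to one of $E$, $E'$, which we call $E_2$. If \eqref{eqlocmin} failed arbitrarily close to $(E_1,E_2,u)$, the function $v$ would be both red and blue.
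\end{proof}

\section{Locally minimising pairs}\label{secpairs}

From here until the proof of Theorem A, we fix a locally minimising pair. We write $T_i=(E_i)_\Sigma$, $V_i=V_{s_i}$, $S_i=\spt\|V_i\|$, and $\Gamma=\Gamma(u)=S_i\cap\Sigma$. Taking complements and replacing $u$ by $1-u$ exchanges the roles of the two indices.

Raising $u$ on $T_1$, or lowering it outside $T_2$, decreases both areas. Hence
\begin{equation}\label{eqorder}
\one_{T_1}\leq u\leq\one_{T_2}.
\end{equation}

\begin{lemm}\label{lemonesided}
If $(F,v)$ is close to $s_1$, with $F\supset E_1$ and $v\geq u$, then $\ell(F,v)\geq W$. The same holds if $(F,v)$ is close to $s_2$, with $F\subset E_2$ and $v\leq u$.
\end{lemm}
\begin{proof}
In the first case, $\ell(F\cup E_2,v)\leq\ell(F,v)+\ell(E_2,u)-\ell(F\cap E_2,u)\leq\ell(F,v)$. Now apply \eqref{eqlocmin} to $(F,F\cup E_2,v)$. The second case is symmetric.
\end{proof}

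\begin{prop}\label{propweights}
Either $u$ is a characteristic function and both $V_i$ are stationary, or there are weights $a_1,a_2\geq0$, $a_1+a_2=1$, with the following property. Given $\Lambda$, there is $C$ such that
\begin{equation}\label{eqalmost}
a_1\ell(F_1,v)+a_2\ell(F_2,v)\geq W-Cr^4
\end{equation}
whenever $(F_1,F_2,v)$ agrees with the pair outside a sufficiently small ball $B_r$, and both new states have mass at most $\Lambda r^2$ in $B_r$.

In the second case, if $u$ is not a characteristic function, then $a_1=a_2$. If it is, then $(\delta V_1,\delta V_2)=(a_2L,-a_1L)$ for a non-zero linear functional $L$ on $\X$, and
\begin{equation}\label{eqsecond}
a_1\delta^2V_1(X)+a_2\delta^2V_2(X)\geq0\quad\text{whenever }L(X)=0 .
\end{equation}
\end{prop}
\begin{proof}
Put $d_i=\ell(F_i,v)-W$, so that $d_i=O(r^2)$.

Suppose that $Z=\{\eta<u<1-\eta\}$ has positive measure for some $\eta>0$. By \eqref{eqorder}, $Z\subset T_2\setminus T_1$. Adding a constant of size $O(r^2)$ to $v$ on $Z\setminus B_r$ makes the two areas equal, without changing their sum. So $d_1+d_2\geq0$, by \eqref{eqlocmin}.

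Suppose now that $u$ is a characteristic function and that the $V_i$ are not both stationary. By \eqref{eqlocmin}, the image of $(\delta V_1,\delta V_2):\X\to\mathbb R^2$ misses the open negative quadrant. So it is a line spanned by some $(a_2,-a_1)$ as above, and this defines $L$. Fix $Y$ with $L(Y)=1$, and flow the competitor along $Y$ for time $d_2-d_1$. The first variations of the competitor along $Y$ are $a_2+O(r^2)$ and $-a_1+O(r^2)$. So both areas become $W+a_1d_1+a_2d_2+O(r^4)$, and \eqref{eqalmost} follows from \eqref{eqlocmin}.

Finally, let $L(X)=0$ and $Q_i=\delta^2V_i(X)$. Flow the pair along $X$ for time $t$, and then along $Y$ for time $(Q_2-Q_1)t^2/2$. Both areas become $W+(a_1Q_1+a_2Q_2)t^2/2+o(t^2)$. This proves \eqref{eqsecond}.
\end{proof}

By symmetry, we assume $a_1\geq a_2$ whenever there are weights. If $a_1>a_2$, then
\begin{equation}\label{eqtrace}
u=\one_{T_1}.
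\end{equation}
Indeed, replacing $u$ by $\one_{T_1}$ in $B_r$ gives $(a_1-a_2)\int_{B_r\cap\Sigma}(u-\one_{T_1})\leq Cr^4$, and Lebesgue's differentiation theorem applies.

\begin{lemm}\label{lemblow}
Rescale the pair by factors $1/r_k\to\infty$ around points $x_k\in\Sigma$. A subsequence converges locally to a triple $(E_1^\infty,E_2^\infty,u^\infty)$ in the Euclidean half-space, and the varifolds converge to those of the limit states. Each limit state is locally minimising for $u^\infty$. The limit satisfies \eqref{eqorder}, and it satisfies \eqref{eqtrace} if $a_1>a_2$.
\end{lemm}
\begin{proof}
Compactness follows from the mass bound in Lemma \ref{lembarrier}. Consider a compactly supported modification of the limit. Choose a large $R$ such that the slices of the rescaled sets on $\partial B_R$ converge in $L^1$, and the limits of the mass measures do not charge $\partial B_R$. We may paste the modification into the rescaled pair inside $B_R$, at the cost of a perimeter that tends to zero.

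First paste only the sets, and keep the rescaled functions $u$. Using $E_i^\infty$ itself, minimality shows that the masses in $B_R$ converge. So the varifolds converge, as in Lemma \ref{lembasic}. Using other sets shows that the limit states are minimising. Now paste whole triples. By \eqref{eqlocmin}, no modification of the limit decreases both areas. If there are weights, then by \eqref{eqalmost} none decreases the weighted sum. Modifying only $u^\infty$ gives the last assertion.
\end{proof}

Suppose that a non-negative combination of $V_1$ and $V_2$ is stationary, and that all $x_k$ are equal. By Theorem \ref{thmGJ}, $E_i^\infty$ is then a cone whenever $V_i$ has a positive coefficient, and Lemma \ref{lemcones} describes it.

\begin{prop}\label{propfree}
Suppose that $u$ is a characteristic function and $V_1$ is stationary. Then $S_1$ satisfies alternative $i)$ of Theorem A.
\end{prop}
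\begin{proof}
The varifolds $V_i$ are integral. Let $x\in\Gamma$, and blow up at $x$.

If $V_2$ is not stationary, the weights are $(1,0)$. By \eqref{eqtrace} for the limit, the tangent varifold of $V_1$ is the interior boundary of $E_1^\infty$. So $\Theta(V_1,x)\leq1/2$. By Theorem \ref{thmGJ}, $S_1$ is smooth and free boundary. By \eqref{eqsecond}, its index is at most one.

Suppose that $V_2$ is also stationary, so that both densities at $x$ are at least $1/2$. We claim that their sum is at most one.
\begin{itemize}
\item If both $E_i^\infty$ are wedges, their traces are nested half-planes, and hence equal. By \eqref{eqorder} there is no mass on $\Pi$, and the sum is one.
\item If neither is a wedge, the tangent varifolds lie in $\Pi$, and by \eqref{eqorder} their densities add up to at most one.
\item If only $E_1^\infty$ is a wedge, then $E_2^\infty$ is the half-space, and its varifold is $\Pi$ with density $1-u^\infty$. By stationarity this density is constant. It vanishes on the trace of $E_1^\infty$, contradicting $\Theta(V_2,x)\geq1/2$. The remaining case is symmetric.
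\end{itemize}
So $S_1$ and $S_2$ are smooth free boundary surfaces with the same boundary. Since $E_1\subset E_2$, the maximum principle and Hopf's lemma show that their components with boundary coincide. By \eqref{eqlocmin}, these components are stable. The closed components of $S_1$ are stable because $s_1$ is minimising.
\end{proof}

By Proposition \ref{propweights}, it remains to consider the cases $a_1>a_2>0$ and $a_1=a_2$.

\section{Unequal weights}\label{secunequal}

In this section $a_1>a_2>0$. Then $u=\one_{T_1}$, and $V=a_1V_1+a_2V_2$ is stationary. A \textit{model} is a triple $(e,\theta_1,\theta_2)$ with $e\in\Pi$ a unit vector, $\theta_1\in[0,\pi]$, $\theta_2\in[\pi/4,\pi]$ and
\[
a_1\cos\theta_1+a_2\cos\theta_2=0 .
\]
It represents the function $\one_{\{e\cdot p<0\}}$ together with the pages of angles $\theta_1$ and $\theta_2$. In every model $\sin\theta_1\geq\kappa:=(1-a_2^2/a_1^2)^{1/2}>0$. The second page, however, may lie in $\Pi$.

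\begin{lemm}\label{lemmodel}
Every blow-up at a point of $\Gamma$ is a model with $\theta_2\geq\pi/2$. The rescalings of $\Gamma$ accumulate only on its edge, and those of $S_i$ converge to its pages locally in the Hausdorff sense.
\end{lemm}
\begin{proof}
Blow up at any $x\in\Sigma$. By \eqref{eqtrace} and Lemma \ref{lemcones}, $u^\infty$ is $0$, $1$, or the characteristic function of a half-plane. In the first two cases $E_1^\infty$ is empty or everything, and $\Theta(V,x)\leq a_2<1/2$. In the third, $E_1^\infty$ is a wedge, and $E_2^\infty$ is either a wedge containing it or the half-space. So the tangent varifolds are pages with a common edge and angles $\theta_1\leq\theta_2\leq\pi$. Stationarity says that they form a model. In this case $\Theta(V,x)=1/2$.

Let $x\in\Gamma$. In any neighbourhood of $x$, both $T_1$ and its complement have positive measure. So the neighbourhood contains a point at which $T_1$ has neither density $0$ nor density $1$. Some blow-up at that point falls in the third case. By upper semicontinuity, $\Theta(V,x)\geq1/2$. Hence every blow-up at $x$ is a model.

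The weighted density of a model at points of $\Pi$ off the edge is at most $a_2<1/2$. By monotonicity, the rescalings of $\Gamma$ cannot accumulate there. Away from $\Gamma$, the $S_i$ are minimal surfaces without boundary in the larger manifold, so varifold convergence implies Hausdorff convergence.
\end{proof}

Let $q\in\Gamma$, and rescale the coordinates centred at $q$ by $1/r$. The pair is \textit{$\eps$-flat at $(q,r)$} if, for some model, we have in $B_1$
\[
S_i\subset\{|n(e,\theta_i)\cdot p|\leq\eps\},\qquad
u=1\text{ on }\{e\cdot p<-\eps/\kappa\},\qquad u=0\text{ on }\{e\cdot p>\eps/\kappa\}.
\]

\begin{prop}\label{propflat}
There are $\eps_0,\rho\in(0,1)$ and $C$ with the following property. If $\eps\leq\eps_0$, $r\leq\eps^2$, and the pair is $\eps$-flat at $(q,r)$, then it is $\rho^{1/2}\eps$-flat at $(q,\rho r)$, with a model within distance $C\eps$ of the first one.
\end{prop}
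\begin{proof}
The constants $\rho$ and $C$ will depend only on the weights. It suffices to prove the conclusion along a subsequence of any sequence of such configurations with $\eps=\eps_k\to0$. We work in rescaled coordinates, rotated so that $e$ is fixed, and often omit the index $k$. The metric is Euclidean up to $O(\eps^2)$ in $C^3(B_1)$. Let $\theta_{i,k}\to\theta_i$, and put $\sigma_{i,k}=\sin\theta_{i,k}$, $\sigma_i=\sin\theta_i$, $n_i=n(e,\theta_{i,k})$ and $t_i=t(e,\theta_{i,k})$. When dealing with $S_i$, we use the coordinates $x=e^\perp\cdot p$ and $\xi=t_i\cdot p$, where $e^\perp\in\Pi$ is a unit vector orthogonal to $e$.

By Lemma \ref{lembarrier}, the trace of $E_i$ equals $u$ outside $\Gamma$. So the limit of $E_i$ in $B_1$ is the wedge of angle $\theta_i$. If $\theta_2=\pi$, the limit of $E_2$ is the half-space, because $E_1\subset E_2$. In all cases $\theta_2\geq\theta_1$, and so $\theta_2\geq\pi/2$. By Lemma \ref{lemblow}, $V_i$ converges to the limit page with multiplicity one. As before, $S_i$ converges to it in the Hausdorff sense. By Allard's theorem \cite{All1}, over compact subsets of the open half-disc $\{\xi>0,\ x^2+\xi^2<1\}$ the surface $S_i$ is a graph
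\[
n_i\cdot p=\eps\,v_{i,k}(x,\xi).
\]
After passing to a subsequence, $v_{i,k}$ converges locally in $C^2$ to a harmonic function $v_i$ with $|v_i|\leq1$.

Let $w_1,w_2$ be the bounded harmonic functions on the disc $D=\{x^2+\xi^2<1/4\}$ that equal $v_1,v_2$ on the open upper half of $\partial D$, and such that $a_1\sigma_1w_1+a_2\sigma_2w_2$ is even in $\xi$ and $\sigma_2w_1-\sigma_1w_2$ is odd in $\xi$. Since $\sigma_1\geq\kappa$, they are well defined and bounded in terms of the weights. For a smooth function $\varphi_0$, they satisfy
\begin{equation}\label{eqlinear}
w_i(x,0)=\sigma_i\varphi_0(x),\qquad \sum_i a_i\sigma_i\,\partial_\xi w_i(x,0)=0 .
\end{equation}

\medskip\noindent\textbf{Claim}: \textit{$n_i\cdot p/\eps-w_i(x,\xi)\to0$ uniformly for $p\in S_i$ with $(x,\xi)$ in a compact subset of $D$.}\medskip

We prove the upper bound. Put $\zeta=(x,\xi)$, $\zeta_\pm=(\pm1/2,0)$ and
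\[
\psi=2-\log|\zeta-\zeta_+|-\log|\zeta-\zeta_-|-\xi-\xi^2 .
\]
On $D$ we have $\psi\geq1$, $\Delta\psi=-2$ and $\partial_\xi\psi(x,0)=-1$. Fix $\eta>0$, and let $\varphi=\varphi_0+\eta\psi(\cdot,0)$. Set $h_i=w_i+\eta\sigma_i\psi$ if $\sigma_i>0$, and $h_2=w_2+\eta\psi$ if $\sigma_2=0$. Let $R<1/2$ be close to $1/2$. Then, for large $k$, the quantity $n_i\cdot p/\eps-h_i$ is less than a negative constant on $S_i\cap\{|\zeta|=R\}$. Near $\zeta_\pm$ this holds because $\psi$ is large, and elsewhere because $v_i-w_i$ is small. We may also assume that $\varphi(x)>2/\kappa$ for $x$ near $\pm R$.

We use the following maximum principle. Suppose $f/\eps=n_i\cdot p/\eps-h(x,\xi)+o(1)$ in $C^2$, where $h$ is bounded in $C^2$ and $\Delta h\leq-c<0$. Then $f|_{S_i}$ has no local maximum outside $\Gamma$. Indeed, at a critical point the tangent plane of $S_i$ is $\ker df$, which is within $O(\eps)$ of $n_i^\perp$. Since $S_i$ is minimal, there $\Delta_{S_i}f=-\eps(\Delta h+o(1))>0$.

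Let $m_k\geq0$ be the least non-negative number such that
\[
y:=e\cdot p-\eps(\varphi(x)+m_k)\leq0\quad\text{on }\Gamma\cap\{|x|\leq R\}.
\]
The numbers $m_k$ are bounded. Put $\tilde p=p-\eps(\varphi(x)+m_k)e$ and $\tilde\xi=t_i\cdot\tilde p$. On $\Pi$ we have
\[
n_i\cdot\tilde p=\sigma_{i,k}\,y,\qquad\tilde\xi=-y\cos\theta_{i,k}.
\]
If $\sigma_i>0$, write $h_i=\sigma_i\varphi(x)+\xi\,g_i(x,\xi)$, and define
\[
f_i=n_i\cdot\tilde p-\eps\,\tilde\xi\,g_i(x,\tilde\xi).
\]
Then $f_i/\eps=n_i\cdot p/\eps-h_i-\sigma_im_k+o(1)$ in $C^2$. So $f_i<0$ on $S_i\cap\{|\zeta|=R\}$. On $\Gamma$ we have $f_i=y(\sigma_{i,k}+\eps g_i\cos\theta_{i,k})\leq0$. By the maximum principle,
\begin{equation}\label{eqbarrier}
f_i\leq0\quad\text{on }S_i\cap\{|\zeta|\leq R\},\qquad\text{if }\sigma_i>0 .
\end{equation}

Suppose that $m_k>0$ for infinitely many $k$. Then $y=0$ at some $q_k\in\Gamma$, whose coordinate $x_k$ stays away from $\pm R$. By Lemma \ref{lemmodel}, a blow-up at $q_k$ is a model for the metric at $q_k$. As $u=0$ where $y>0$, the limit function is the characteristic function of $\{dy<0\}$. The Euclidean angles $\alpha_i$ of the pages satisfy
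\begin{equation}\label{eqsnellk}
a_1\cos\alpha_1+a_2\cos\alpha_2=O(\eps^2).
\end{equation}
If $\sigma_i>0$, then \eqref{eqbarrier} and $f_i(q_k)=0$ show that $df_i\leq0$ on the $i$-th page. That is,
\[
\sin(\alpha_i-\theta_{i,k})\leq\eps\,g_i(x_k,0)\cos(\alpha_i-\theta_{i,k})+O(\eps^2).
\]
Hence $\alpha_i\leq\theta_{i,k}+\eps g_i(x_k,0)+O(\eps^2)$, and
\begin{equation}\label{eqangle}
\cos\alpha_i\geq\cos\theta_{i,k}-\eps\,\sigma_i\,\partial_\xi h_i(x_k,0)-o(\eps).
\end{equation}

We check that \eqref{eqangle} also holds for $i=2$ when $\sigma_2=0$. It suffices to prove $\alpha_2\leq\theta_{2,k}+O(\eps)$. Let $b(x,\xi)=(x-x_k)^2+\xi-2\xi^2$, so that $\Delta b=-2$. Consider
\[
f=n_2\cdot\tilde p-\eps K\,b(x,\tilde\xi)\quad\text{on }S_2\cap\{|x-x_k|\leq\delta,\ \xi\leq\delta\},
\]
for a small fixed $\delta$. If the constant $K$ is large, $f<0$ where $|x-x_k|=\delta$ or $\xi=\delta$. If $\sigma_{2,k}<2K\eps$, then $\alpha_2\leq\pi\leq\theta_{2,k}+O(\eps)$. Otherwise, on $\Gamma$ we have $f\leq\sigma_{2,k}y+2K\eps|y|\leq0$. Then $f\leq0$ by the maximum principle, and the preceding computation at $q_k$ gives $\alpha_2\leq\theta_{2,k}+K\eps+O(\eps^2)$.

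Summing \eqref{eqangle} with the weights, and using \eqref{eqlinear}, we get
\[
a_1\cos\alpha_1+a_2\cos\alpha_2\geq\eps\eta\sum_ia_i\sigma_i^2-o(\eps).
\]
This contradicts \eqref{eqsnellk}. So $m_k=0$ for large $k$. Now \eqref{eqbarrier} gives $n_i\cdot p/\eps\leq h_i+o(1)$ when $\sigma_i>0$. When $\sigma_2=0$, the function $n_2\cdot p-\eps h_2$ is negative on $\Gamma$, because there $n_2\cdot p=o(\eps)$ and $h_2\geq\eta-o(1)$. So the maximum principle applies to it directly. Letting $R\to1/2$ and $\eta\to0$ proves the upper bound.

For the lower bound, replace $\eta$ by $-\eta$ and reverse the inequalities. The only difference is in the angle estimate for $\sigma_2=0$. Now $y\geq0$ and $\tilde\xi\geq0$ on $\Gamma$, so $n_2\cdot\tilde p+\eps Kb(x,\tilde\xi)$ is non-negative on $\Gamma$ whatever $\sigma_{2,k}$ is. Since $\alpha_2\geq\pi/2-o(1)$, this barrier gives $\alpha_2\geq\theta_{2,k}-O(\eps)$. The Claim is proved.

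\medskip
Since $0\in\Gamma$, we have $w_i(0)=0$. By \eqref{eqlinear},
\[
w_i=\sigma_i\beta x+\gamma_i\xi+O(|\zeta|^2),\qquad a_1\sigma_1\gamma_1+a_2\sigma_2\gamma_2=0,
\]
with constants depending only on the weights. Define a new model by letting $\tilde e$ be the direction of $e-\eps\beta e^\perp$, and $\tilde\theta_2=\min\{\pi,\theta_{2,k}+\eps\gamma_2\}$.

The truncation at $\pi$ only costs $o(\eps)$. Indeed, if $\theta_2=\pi$, the inequality $z\geq0$ on $S_2$ reads $\eps|\cos\theta_{2,k}|v_{2,k}\leq\sigma_{2,k}\xi$. This gives $\gamma_2\leq\liminf(\pi-\theta_{2,k})/\eps_k$. Snell's law now yields $\tilde\theta_1=\theta_{1,k}+\eps\gamma_1+o(\eps)$, and therefore
\[
n(\tilde e,\tilde\theta_i)=n_i-\eps(\sigma_i\beta e^\perp+\gamma_it_i)+o(\eps).
\]
By the Claim, $|n(\tilde e,\tilde\theta_i)\cdot p|\leq C\rho^2\eps+o(\eps)$ on $S_i\cap B_\rho$. This is at most $\rho^{3/2}\eps$ if $\rho$ is small and $k$ is large. In particular $\Gamma\cap B_\rho\subset\{|\tilde e\cdot p|\leq\rho^{3/2}\eps/\kappa\}$. The function $u$ is constant on each side of this strip, with the required values.
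\end{proof}

\begin{thm}\label{thmunequal}
If $a_1>a_2>0$, then $u$ is the characteristic function of a $C^{1,1/2}$ region. The $S_i$ are $C^{1,1/2}$ surfaces with boundary $\Gamma$, transversal to $\Sigma$, and \eqref{snell} holds.
\end{thm}
\begin{proof}
Let $x\in\Gamma$. By Lemma \ref{lemmodel}, there is $r\leq\eps_0^2$ such that the pair is $\eps_0$-flat at $(q,r)$ for all $q\in\Gamma$ near $x$. Proposition \ref{propflat} can be iterated, since it preserves the condition $r\leq\eps^2$. So each such $q$ has a model with respect to which the pair is $C\lambda^{1/2}$-flat at $(q,\lambda)$ for all $\lambda\leq r$. Comparing at the scale $|q-q'|$ shows that the models are $1/2$-H\"older in $q$. Since $u$ takes different values on the two sides of each strip, $\Gamma$ is a $C^{1,1/2}$ curve.

At distance $d$ from $\Gamma$, Allard's theorem and interior estimates represent $S_i$ as a graph over the page of the nearest point. This graph has gradient $O(d^{1/2})$ and Hessian $O(d^{-1/2})$. So $S_i$ is $C^{1,1/2}$ up to $\Gamma$. As $\nu_i^T=\cos\theta_i\,e$, equation \eqref{snell} holds.

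We know that $S_1$ is transversal to $\Sigma$. Suppose $\theta_2=\pi$ at some point. Near it, $S_2$ is the graph $z=w$ of a positive function on a $C^{1,1/2}$ domain of $\Sigma$, which vanishes on the boundary. Since $\Sigma$ is strictly mean convex and $\nabla w$ is small, the minimal surface equation gives $a^{ij}w_{ij}<0$ with uniformly elliptic coefficients. Hopf's lemma holds in $C^{1,\alpha}$ domains (see \cite{AN}), and contradicts the vanishing of $\nabla w$ at the point.
\end{proof}

\section{Equal weights}\label{secequal}

In this section $a_1=a_2$, and we do not assume that $u$ is a characteristic function. In the double of $\Omega$, consider the set $\mathbf E$ equal to $E_1$ in the first half and to $E_2$ in the second. The perimeter of the set formed in this way from $F_1$, $F_2$ is
\[
P(F_1)+P(F_2)+|(F_1)_\Sigma\,\Delta\,(F_2)_\Sigma|=\ell(F_1,v)+\ell(F_2,v),
\]
for any $v$ between the characteristic functions of the two traces. By \eqref{eqorder} and \eqref{eqalmost}, $\mathbf E$ minimises perimeter in small balls $B_r$ up to an error $Cr^4$. The doubled metric is Lipschitz in Fermi coordinates. In dimension at most seven, a set that minimises the perimeter of a H\"older metric up to an error $Cr^{n-1+\beta}$, where $n$ is the dimension and $\beta>0$, has $C^{1,\alpha}$ boundary for some $\alpha>0$ \cite{Sim}. So $M=\partial\mathbf E$ is a $C^{1,\alpha}$ surface.

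\begin{thm}\label{thmequal}
The surface $M$ is transversal to $\Sigma$. Consequently, $u$ is the characteristic function of a $C^{1,\alpha}$ region, the $S_i$ are $C^{1,\alpha}$ surfaces with boundary $\Gamma$, transversal to $\Sigma$, and \eqref{snell} holds.
\end{thm}

The second assertion follows from the first, from \eqref{eqorder}, and from the continuity of the tangent plane of $M$ across $\Sigma$.

Suppose that $M$ is tangent to $\Sigma$ at a point. Take coordinates $y$ on $\Sigma$ centred there, and let $z$ be the signed distance to $\Sigma$, positive in the first half. Since $E_1\subset E_2$, locally $\mathbf E=\{z<w(y)\}$, where $w\in C^{1,\alpha}$, $w(0)=0$ and $\nabla w(0)=0$. The area of the graph of $w$ is
\[
J(w)=\int G(y,|w|,\nabla w)\,dy,
\]
where $G(y,z,p)$ is smooth, uniformly convex in $p$ for small $p$, and $G_p(y,z,0)=0$. By strict mean convexity, $G_z\leq-c<0$ near the origin. We work in a small disc of the $y$-plane. We evaluate the derivatives of $G$ at $(y,|w|,\nabla w)$, put $a^{ij}=G_{p_ip_j}$, and set $\sgn0=0$.

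\begin{lemm}\label{lemW2p}
The function $w$ belongs to $W^{2,p}$ for all $p<\infty$, and
\begin{equation}\label{eqEL}
\dv G_p=\sgn(w)\,G_z\quad\text{almost everywhere}.
\end{equation}
Moreover, $|\nabla w(y)|\leq C|y|\log(1/|y|)$ near the origin.
\end{lemm}
\begin{proof}
Where $w\neq0$, the function $w$ is smooth and \eqref{eqEL} is the minimal surface equation. In the open set $U=\{\nabla w\neq0\}$, the zeros of $w$ form a $C^1$ curve, across which $G_p$ is continuous. So \eqref{eqEL} holds weakly in $U$. By difference quotients, $w\in W^{2,2}_{loc}(U)$, and each $w_l=\partial_lw$ solves
\[
\partial_i(a^{ij}\partial_jw_l)=\partial_ih^i\quad\text{in }U,
\]
with $h^i$ bounded. Test with $\chi^2(\pm w_l-\eps)_+$, where $\chi$ is a fixed cut-off. This function has compact support in $U$. We obtain a bound for $\int\chi^2|\nabla(\pm w_l-\eps)_+|^2$ that is independent of $\eps$. Hence $w\in W^{2,2}$.

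Almost everywhere on $\{w=0\}$, both $\nabla w$ and $D^2w$ vanish. This proves \eqref{eqEL}. In particular $a^{ij}w_{ij}$ is bounded. As the $a^{ij}$ are H\"older continuous, $w\in W^{2,p}$ for all $p$ \cite[Chapter 9]{GT}.

Make a linear change of coordinates so that $a^{ij}(0)=\delta^{ij}$. Then $|\Delta w|\leq C+C|y|^\alpha|D^2w|$. For $p>2/\alpha$, the averages of $|\Delta w|^p$ over discs centred at the origin are therefore bounded. Represent $\nabla w(y)-\nabla w(0)$ by the Newtonian potential, up to a smooth term. The disc of radius $2|y|$ contributes $O(|y|)$, and so does each of the $O(\log(1/|y|))$ dyadic annuli outside it.
\end{proof}

For a compact set $K$, define
\[
m_\pm(K)=\liminf_{t\downarrow0}\frac1t\,\big|\{y\in K:0\leq\pm w(y)<t\}\big| .
\]

\begin{lemm}\label{lemmass}
For all $r,N>0$, there is a compact set $K\subset B_r\setminus\{0\}$ with $m_+(K)\geq N$ and $m_-(K)\geq N$.
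\end{lemm}
\begin{proof}
By symmetry, and taking a union, it suffices to treat $m_+$. The assertion is obvious if $\{w=0\}\cap B_r$ has positive measure, so assume it does not. By \eqref{eqEL}, $\sgn(w)a^{ij}w_{ij}\leq0$ near the origin. The strong maximum principle then shows that $w$ takes both signs in every neighbourhood of $0$.

Suppose first that, on every sufficiently small circle $\partial B_\lambda$, the function $w$ takes both a positive value and a non-positive value. By Lemma \ref{lemW2p}, for small $t$ the set $\{0\leq w<t\}\cap\partial B_\lambda$ has length at least $t/(C\lambda\log(1/\lambda))$. By Fatou's lemma,
\[
m_+(\{r_2\leq|y|\leq r_1\})\geq\int_{r_2}^{r_1}\frac{d\lambda}{C\lambda\log(1/\lambda)},
\]
which diverges as $r_2\to0$.

Otherwise, there are radii $\lambda_j\downarrow0$ such that either $w\leq0$ on all the circles $\partial B_{\lambda_j}$, or $w>0$ on all of them. Let $R_j$ be the open annuli between consecutive circles. In the first case, infinitely many $R_j$ contain a point where $w>0$, and we put $D_t=R_j\cap\{w>t\}$. In the second, infinitely many contain a point where $w<0$, and we put $D_t=R_j\cap\{w<t\}$.

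For small $t>0$, the set $D_t$ is non-empty and relatively compact in $R_j$. For almost every such $t$ its boundary is smooth. Since $G_p\cdot\nabla w\geq c|\nabla w|^2$, the divergence theorem and \eqref{eqEL} give $\int_{\partial D_t}|\nabla w|\leq C|D_t|$. By the Cauchy--Schwarz and isoperimetric inequalities,
\[
\int_{\partial D_t}\frac1{|\nabla w|}\geq\frac{|\partial D_t|^2}{C|D_t|}\geq c>0,
\]
with $c$ independent of $j$. By the coarea formula, each of these annuli contributes at least $c$ to $m_+$. Take for $K$ the closure of the union of sufficiently many of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmequal}]
Let $\psi$ be compactly supported near the origin and small in $C^1$. Taylor's formula and \eqref{eqEL} give
\begin{equation}\label{eqexpand}
J(w+\psi)-J(w)\leq C\|\psi\|_{H^1}^2-c\int\big(|w+\psi|-|w|-\sgn(w)\psi\big).
\end{equation}
The last integrand is non-negative. Suppose that $\psi$ equals a small constant $t$ on a set $K$ as in Lemma \ref{lemmass}. On the part of $K$ where $tw\leq0$ and $|w|<|t|$, the integrand is at least $|t|-|w|$. So its integral over $K$ is at least $Nt^2/4$.

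Fix $N$ large compared with $C/c$. Points have zero capacity in the plane. So we can choose smooth functions $\psi_1,\psi_2\geq0$, with disjoint compact supports in a small punctured disc and with $\|\psi_j\|_{H^1}\leq1$, each equal to $1$ on a set as in Lemma \ref{lemmass}. For $t=(t_1,t_2)$ in a sufficiently small circle $\mathcal C$ around the origin, put $w_t=w+t_1\psi_1+t_2\psi_2$. By \eqref{eqexpand}, $J(w_t)<J(w)$.

The function $w_t$ defines a modification of $\mathbf E$, and thus sets $F_1^t,F_2^t\subset\Omega$. Call $v\in\K$ \textit{admissible} if it equals $u$ outside the disc, and $\one_{\{w_t>0\}}\leq v\leq\one_{\{w_t\geq0\}}$ inside. Write $\ell_i=\ell(F_i^t,v)$. Up to fixed additive constants,
\[
\ell_1=\int v\,G(y,|w_t|,\nabla w_t),\qquad \ell_2=\int(1-v)\,G(y,|w_t|,\nabla w_t).
\]
For all admissible $v$, we have $\ell_1+\ell_2<2W$. By \eqref{eqlocmin}, $\ell_1$ and $\ell_2$ are not both less than $W$.

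Let $\mathcal C_i$ be the set of $t\in\mathcal C$ such that $\ell_i<W$ for every admissible $v$. These sets are disjoint. They are open, because the integrals of $G$ over $\{w_t\geq0\}$ and over $\{w_t\leq0\}$ are upper semicontinuous in $t$. They cover $\mathcal C$: otherwise, a convex combination of two admissible functions would give $\ell_1=\ell_2<W$. So one of them is the whole circle.

However, if $t_1,t_2\geq0$, then $F_1^t\supset E_1$ and $v=\max(u,\one_{\{w_t>0\}})$ is admissible. By Lemma \ref{lemonesided}, $t\notin\mathcal C_1$. Similarly, $t\notin\mathcal C_2$ if $t_1,t_2\leq0$. This contradiction shows that $M$ is nowhere tangent to $\Sigma$.
\end{proof}

\section{Proofs of the main theorems}\label{secproofs}

\begin{proof}[Proof of Theorem A]
By Theorem \ref{thmalt} and Proposition \ref{propfree}, we may assume that there is a locally minimising pair with positive weights, as in Proposition \ref{propweights}. By Theorems \ref{thmunequal} and \ref{thmequal}, $u=\one_A$, and the $S_i$ are $C^{1,\alpha}$ surfaces, transversal to $\Sigma$, that satisfy \eqref{snell}.

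Near a point of $\Gamma$, in suitable Fermi coordinates, $S_i$ is a graph $x_2=f_i(x_1,z)$, with $f_1=f_2$ on $\{z=0\}$. Let $f$ be $f_1(x_1,z)$ for $z\geq0$, and $f_2(x_1,-z)$ for $z\leq0$. By minimality and \eqref{snell}, $f$ is a critical point of the weighted area. This is an elliptic integral whose integrand is smooth on each side of $\{z=0\}$. The difference quotients of $f$ in $x_1$ solve linear divergence form equations whose coefficients are H\"older continuous on each side. By the Schauder estimates for transmission problems \cite[Chapter III, \S16]{LU}, $\partial_1f$ is $C^{1,\alpha}$ on each side, up to $\{z=0\}$. The equation then controls $\partial_z^2f$. Iterating, the $f_i$ are smooth.

By Proposition \ref{propweights}, $\delta S_1=a_2L$ and $\delta S_2=-a_1L$ with $L\neq0$. So neither surface is free boundary, and \eqref{eqsecond} is the asserted second order inequality. This proves $ii)$.

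In both alternatives, $A$ is clearly critical. Positivity of the width is \eqref{eqpositive}. By Lemma \ref{lembarrier}, neither $\emptyset$ nor $\Omega$ is a minimiser for $A$. Hence $W<\min\{|A|,|\Sigma\setminus A|\}\leq|\Sigma|/2$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The assertion about the index is immediate. By Theorem A, it remains to show that no smooth critical region $A$ has $\A(A)<W$. Suppose one does. By Lemma \ref{lembasic}, it has a smallest minimiser $E$ and a largest minimiser $E'$. Both have the colour of $\one_A$. We prove that $E$ is red. The same argument, with the inclusions reversed, shows that $E'$ is blue, which is a contradiction.

Let $S$ be the surface bounding $E$, and $\theta$ its angle with $\Sigma$, measured inside $E$. If $\theta>\pi/2$ at some point, the angles of all minimisers are at least $\theta$ near that point. Pushing $\partial A$ outwards there would decrease all their areas to first order. Since $A$ is critical, $\theta\leq\pi/2$ everywhere.

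Hence the outward normal of $E$ along $S$ extends to a Lipschitz vector field of norm at most one that does not point out of $\Omega$ along $\Sigma$. By the divergence theorem, there is $\Lambda$ such that
\[
P(E)\leq P(G\cup E)+\Lambda|G\setminus E|\quad\text{for all }G .
\]

By Lemma \ref{lemcolour}, there is a set $F$ of least perimeter among the subsets of $E$ that have the colour of $E$. If $G$ is close to $F$ in $L^1$, the same lemma gives $P(G\cap E)\geq P(F)$. Therefore
\[
P(G)\geq P(G\cap E)+P(G\cup E)-P(E)\geq P(F)-\Lambda|G\Delta F| .
\]
So the interior boundary of $F$ is $C^{1,\alpha}$ away from $\Sigma$, and has bounded mean curvature with respect to $\X$. The blow-ups of $F$ at points of $\Sigma$ are perimeter-minimising cones. By Lemma \ref{lemcones} and Theorem \ref{thmGJ}, this boundary is $C^{1,\alpha}$ up to $\Sigma$, and orthogonal to it.

If $F_\Sigma$ is empty, then $F$ is red, and so is $E$. Otherwise, since $F_\Sigma\subset A\neq\Sigma$, the interior boundary of $F$ has a component $N$ with $\partial N\neq\emptyset$. Suppose $N$ meets $S$ at a point. As $F\subset E$ and $\theta\leq\pi/2$, the surfaces are tangent there, so they are locally ordered graphs over a disc or a half-disc. The first variation of $S$ is non-negative for outward variations, and that of $N$ is non-negative for inward variations. This includes variations that move the boundary along $\Sigma$. So the difference of the graphs is a non-negative weak supersolution of a linear elliptic equation with the natural boundary condition. By even reflection and the weak Harnack inequality, it vanishes identically.

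Thus $N$ is disjoint from $S$, or is a component of $S$. In both cases, $N$ is a smooth two-sided free boundary minimal surface whose area does not decrease under small deformations into $F$. The first eigenfunction of its index form has a sign, so $N$ is stable. This contradicts $(\star)$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The sets $\psi(\{f\leq t\})$ form a sweepout, which gives one inequality. For the other, fix $\eps>0$ and a sweepout with $\max\A\leq W+\eps$. Choose finitely many of its sets, from $\emptyset$ to $\Sigma$, with consecutive ones $\eps$-close in $L^1$. By Vitali's covering theorem, there are finitely many disjoint smooth closed discs, each of area at most $\eps$, such that each chosen set is $\eps$-close to a union of these discs. In particular, the discs cover $\Sigma$ up to area $\eps$.

Adding or removing one disc at a time, we find unions of discs $X_0=\emptyset,X_1,\dots,X_m$ such that $X_m$ contains all the discs, each $X_j\setminus X_{j-1}$ has at most one disc, and $\A(X_j)\leq W+C\eps$. Here $C$ is an absolute constant. Among sequences of this length with these three properties, minimise first $\sum\A(X_j)$, and then $\sum|X_j|$.

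Following \cite{BS}, we show that this sequence is increasing. If $\A(X_{j-1}\cup X_j)<\A(X_j)$, we could improve it by replacing $X_j$ with $X_{j-1}\cup X_j$. So the opposite inequality holds, and Lemma \ref{lembasic} gives $\A(X_{j-1}\cap X_j)\leq\A(X_{j-1})$. We may therefore replace $X_{j-1}$ by $X_{j-1}\cap X_j$, and minimality forces $X_{j-1}\subset X_j$.

Thus the discs can be labelled so that $\A(D_1\cup\dots\cup D_j)\leq W+C\eps$ for all $j$. Choose smooth discs $D_j'\subset\Sigma$ with $\max_{D_j'}f<\min_{D_{j+1}'}f$. Since $\Sigma$ is connected, some diffeomorphism $\psi$ maps each $D_j'$ onto $D_j$. Every set $\psi(\{f\leq t\})$ is within $2\eps$ of some $D_1\cup\dots\cup D_j$, $j\geq0$. As $\A$ is $1$-Lipschitz, the theorem follows.
\end{proof}

\section{Examples}\label{secexamples}

\begin{exam}
Let $\Omega$ be the Euclidean unit ball. The sweepout by horizontal circles gives $\mathcal S(\Sigma)\leq\pi$. The sharp trace inequality $\min\{|E_\Sigma|,|\Sigma\setminus E_\Sigma|\}\leq2P(E)$, see \cite[Chapter 9]{Maz}, shows that $\A(A)\geq\pi$ whenever $|A|=2\pi$. So $\mathcal S(\Sigma)=\pi$, and an equatorial disc realises alternative $i)$.
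\end{exam}

\begin{exam}\label{exam2}
Let $\Omega$ be a ball with a smooth metric $dr^2+f(r)^2g_{S^2}$, $r\leq R$, such that $f(r)=1-\eps(R-r)$ on $[R-L,R]$. Here $L$ is large and fixed, and $\eps>0$ is small. Then $\Sigma$ is a strictly convex unit round sphere. The proof of \eqref{eqpositive} only uses a collar, so $\mathcal S(\Sigma)\geq c>0$ with $c$ independent of $\eps$.

Suppose alternative $i)$ holds, with region $A$ and surface $S$, so that $|S|<2\pi$. Let $S_0$ be the union of the components of $S$ with boundary. By the monotonicity formula, $S_0$ stays in $\{r>R-L\}$ if $L$ is large. There, the conformal vector field $f\partial_r$ has divergence $2\eps$ on every plane. Since $S_0$ is minimal and free boundary, the length of $\partial A$ is $2\eps|S_0|\leq4\pi\eps$. By the isoperimetric inequality on the sphere,
\[
\mathcal S(\Sigma)\leq\min\{|A|,|\Sigma\setminus A|\}\leq C\eps^2 .
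\]
This is impossible for small $\eps$. So the width of these spheres is realised by a smooth curve bounding two different area-minimising surfaces as in $ii)$, and by no area-minimising free boundary surface.
\end{exam}

\end{document}
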